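\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\bbK}{\mathbb{K}}
\newcommand{\Ql}{\Q_\ell}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cB}{\mathscr{B}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\cV}{\mathscr{V}}
\newcommand{\cX}{\mathscr{X}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\Vtx}{\mathsf{V}}
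\newcommand{\Dir}{\mathsf{Dir}}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\trd}{trdeg}
\DeclareMathOperator{\spe}{sp}

\title{Euler characteristics in difference algebraic geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section*{Introduction}

\subsection{Difference equations and the Frobenius}

A system of polynomial equations
$$
F_i(x,\sigma x,\ldots,\sigma^r x)=0
$$
in a tuple of unknowns $x$ defines an affine difference scheme $X$. Suppose that the coefficients lie in $\bar\F_p$, and let $q$ be a power of $p$. Reading $\sigma$ as the $q$-th power map, we obtain an ordinary variety
$$
M_q(X),
$$
the \emph{Frobenius reduction} of $X$. Sets of rational points, Lang coverings and Deligne--Lusztig varieties are all assembled from such reductions, and so is the intersection of any correspondence with a graph of Frobenius.

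The degree of $M_q(X)$ grows with $q$. Hence the constructibility theorems for families of finite type do not tell us how its cohomology depends on $q$.

\subsection{Counting points}

When the reductions are finite, the only cohomological invariant is the number of points, and it is well understood. Hrushovski \cite{Hr} found its leading term, and Ryten and Toma\v si\'c \cite{RT} extended his estimate to definable sets. Toma\v si\'c \cite{To1} introduced the associated zeta functions. Shuddhodan \cite{Sh} proved that the counts attached to a quasi-finite correspondence have a rational generating series, and Shuddhodan and Varshavsky \cite{SV} expressed them as sums of traces.

\subsection{From point counts to cohomology}

The manuscript \cite{To2} sets out to equip difference algebraic geometry with a cohomology theory as serviceable as the classical one. A basic question for such a programme is whether the uniformity in $q$ persists when $M_q(X)$ has positive dimension, so that higher cohomology is present. We answer it, in all dimensions, for the Euler characteristic
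$$
\chi(V)=\sum_i(-1)^i\dim H^i_c(V,\Ql).
$$
By a \emph{Weil $p$-number} we mean an algebraic integer all of whose conjugates have absolute value $p^{w/2}$, for some integer $w\geq0$.

\begin{theorem}\label{thmA}
For every $N$ there exists $p_0$ with the following property. Let $p>p_0$, and let $X$ be defined by at most $N$ difference equations in at most $N$ unknowns, of order and degree at most $N$, with coefficients in $\bar\F_p$. Then there are finitely many algebraic numbers $c_i$ and Weil $p$-numbers $\alpha_i$ such that
$$
\chi\bigl(M_{p^n}(X)\bigr)=\sum_i c_i\,\alpha_i^{\,n}
$$
for all sufficiently large $n$.
\end{theorem}

We assume no smoothness, properness, tameness or quasi-finiteness. In particular, for a system with integer coefficients and for almost all $p$, the zeta function
$$
\exp\sum_{n\geq1}\chi(M_{p^n}(X))\frac{T^n}{n}
$$
has a rational logarithmic derivative, and its finite singularities are reciprocals of Weil $p$-numbers.

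The theorem follows from a statement which is uniform in $p$ and in the coefficients. Let us call a subset of $\bar\F_p^{\,n}$ \emph{$\sigma$-definable} if it is given by a first-order formula of difference rings which does not depend on $p$ or $q$. For each $q$ such a set is constructible.

\begin{theorem}\label{thmB}
Let $W_c$ be a $\sigma$-definable family of sets. There exist $\sigma$-definable families of \emph{finite} sets $A_c$, $B_c$ and integers $r\geq1$, $e\geq0$ such that, for all large $p$, all powers $q$ of $p$ and all $c$,
$$
\left|\chi(W_c)-\frac{\#A_c-\#B_c}{r\,q^{e}}\right|\leq\frac1q.
$$
\end{theorem}

Since $\chi(W_c)$ is an integer, this determines it exactly.

\subsection{The role of wild ramification}

Over the complex numbers, one computes Euler characteristics by fibring a variety and multiplying. For Frobenius reductions this fails however large $p$ is, because the equations have degree at least $p$. For instance, the curve
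$$
\sigma y-y=\sigma x-cx
$$
reduces to an \'etale cover of degree $q$ of the $x$-line. Its Euler characteristic is $q$ if $c=1$, and $1$ otherwise. The correction terms are Swan conductors, and they carry arithmetic information. If $P$ runs over an elliptic curve $E$ with Weierstrass coordinate $x$, then the reduction of $\sigma y-y=x(P-\sigma P)$ has Euler characteristic $-(3q-2)\,\#E(\F_q)$.

We must therefore control the Swan conductors of direct images whose rank grows with $q$. We proceed in four stages.

{\bf Conductors from discs.} The Swan conductor of a sheaf on a line is an integral of Euler characteristics over non-archimedean discs. This brings in varieties over a valued field.

{\bf Integrating out one variable.} We define an Euler characteristic for sets having both valued field and residue field coordinates. We then trade the former for the latter, one at a time. At the end we are left with a variety over the residue field, of smaller dimension than the one we started with.

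{\bf Uniformity in $q$.} The trade requires a decomposition of a curve into discs. We show that the reductions of a difference curve admit such decompositions given by formulas independent of $q$.

{\bf Counting.} The induction involves dividing by numbers of points, so it only yields asymptotic expansions in $q$. Integrality and a theorem of Borel turn these into the exact formula of \ref{thmA}.

\subsection{Organisation of the material}

The first part concerns a single algebraically closed valued field, and no difference operator occurs in it. Its main result is \ref{fubini}. In the second part we show that this result can be applied uniformly to Frobenius fields (\ref{uniform}), and we prove the two theorems in Section~\ref{s:main}. Section~\ref{s:lit} discusses related work and the origins of the methods.

\subsection{Scope}

We exclude finitely many primes, depending only on the shape of the equations, because the proof of \ref{charts} takes place in residue characteristic zero. We do not know whether this restriction is necessary. We make no claim about individual Betti numbers.

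\part{Euler characteristics over a valued field}

\section{Valued field essentials}

\subsection{Conventions}\label{conv}

Let $k$ be an algebraically closed field of characteristic $p>2$, and let $\ell\neq p$ be a prime. Let $K$ be the completed algebraic closure of $k((t))$, with valuation $v:K^\times\to\Q$ such that $v(t)=1$, valuation ring $\cO$ and maximal ideal $\m$. We write $\bar a$ for the residue of $a\in\cO$. Thus $k$ is both a subfield and the residue field of $K$.

Universal homeomorphisms change neither geometric points nor \'etale cohomology, and we treat them as isomorphisms. In particular, a Galois cover may have an inseparable part.

We write $B(c,r)=\{x:v(x-c)\geq r\}$ for a \emph{closed ball}. Its \emph{residue classes} are the \emph{open discs} $\{x:v(x-c')>r\}$ with $c'\in B(c,r)$. A \emph{ball} is a closed ball, an open disc or a point.

A \emph{model} of a $K$-variety $U$ is a proper flat $\cO$-scheme $\cX$ whose generic fibre contains $U$ as a dense open subset. The specialisation map $\spe:U(K)\to\cX(k)$ is surjective, and its fibres are the \emph{formal fibres}.

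\subsection{Definable sets}\label{acvf}

The word \emph{definable} refers to the valued field $K$, with parameters, and we allow quotients by definable equivalence relations. We use the following consequences of quantifier elimination, see \cite{HHM}.
\begin{enumerate}
\item If $\Theta\subseteq U(K)\times k^n$ is definable, then, after shrinking $U$ to a dense open subset, there is a model $\cX$ such that $\Theta$ is the preimage of a constructible subset of $\cX_k\times\bbA^n$. In particular, a definable map from the $\cO$-points of a smooth $\cO$-curve to $k^n$ is constant on all but finitely many formal fibres.
\item Definable subsets of $k^n$ and their definable quotients are constructible sets.
\item The value group is o-minimal, and a definable family of subsets of $k^n$ indexed by the value group is piecewise constant.
\end{enumerate}

\subsection{Curves}\label{curves}

We use the standard structure theory of analytic curves \cite{BPR}. The formal fibres of a semistable model are open discs at smooth points and open annuli at nodes. A point of type 2 has a residue curve, whose points are the \emph{directions} at it. A finite morphism induces finite morphisms of residue curves. On the line, points of type 2 are closed balls, and the direction towards $\infty$ is called \emph{upward}. The quotient of a semistable model by a finite group is semistable \cite[Appendice]{Ra}.

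We also use the stable modification theorem \cite[1.2--1.6]{Te}, which refines \cite{dJ}. A flat curve with a flat multisection over an integral base, whose generic fibre is smooth with distinct marks, admits a stable modification after an alteration of the base. Over a normal base this modification is unique, so group actions extend to it.

\subsection{Nearby cycles}\label{nearby}

For a model $\cX$ of $U$, with $j:U\to\cX_K$, we put
$$
\Psi_\cX=R\Psi(j_!\Ql).
$$
This is a constructible complex on $\cX_k$, and $R\Psi$ commutes with proper direct images and smooth pullbacks \cite[4.2]{Hu}.

\begin{lemma}\label{nodes}
Let $\cB$ be a model of $U$, and let $f:\cC\to\cB$ be a proper semistable marked curve which is smooth over $U$. Regard $\cC$ as a model of the complement of the marks in $\cC|_U$. Then
\begin{enumerate}
\item $\Psi_\cC=f^*\Psi_\cB$ at smooth unmarked points;
\item $\Psi_\cC=0$ at marked points;
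\item along nodes with ordered branches, the cohomology sheaves of $\Psi_\cC$ are canonically those of $f^*\Psi_\cB\oplus f^*\Psi_\cB(-1)[-1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) is smooth base change. Item (2) follows by comparing $\cC$ with the marked section, since both are smooth over $\cB$ at a marked point.

At a node, the curve is \'etale locally $uu'=a$, with $a$ invertible on $U$. The non-smooth locus of $f$ is quasi-finite, so, by a theorem of Deligne (see \cite{Or}), the direct image along the map of strict localisations commutes with base change. Over $U$ its stalks are the cohomology of an annulus. This has a basis consisting of $1$ and the Kummer class of $u$, and the latter depends only on the ordering of the branches. The projection formula gives (3).
\end{proof}

\section{Mixed sets}

\begin{definition}\label{mixed}
Let $S\subseteq K^j\times K^N$ be constructible, with finite fibres over $K^j$. Let $E$ be a definable partial equivalence relation on $S\times k^n$ which only relates elements lying over the same point of $K^j$. The quotient
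$$
\Omega=\dom(E)/E\to K^j,
$$
or any set in definable bijection with it over $K^j$, is a \emph{mixed set over $K^j$}.

The fibres $\Omega_b$ are constructible sets over $k$. We say that $\dim\Omega\leq d$ if, for every $e\geq0$, the set $\{b:\dim\Omega_b\geq e\}$ has dimension at most $d-e$.
\end{definition}

\subsection{Presentations}

Let $U\subseteq\bbA^j_K$ be locally closed. A \emph{presentation} of $\Omega$ over $U$ consists of a torsor $U'\to U$ under a finite group $G$, an equivariant model $\cX$ of $U'$, an equivariant morphism $h:Z\to\cX_k$ from a quasi-projective $G$-variety over $k$, and a definable bijection
$$
\Omega|_U\simeq\bigl(U'(K)\times_{\cX(k)}Z(k)\bigr)/G
$$
over $U(K)$. We attach to it the integer
$$
\sum_i(-1)^i\dim H^i_c(Z,h^*\Psi_\cX)^G.
$$

\begin{proposition}\label{chi}
Every mixed set admits presentations over the strata of some partition of $\bbA^j_K$. The sum $\chi(\Omega)$ of the attached integers depends only on $\Omega$ up to definable bijection over $K^j$, and it is additive.
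\end{proposition}

\begin{proof}
By noetherian induction we may work over a dense open subset $U$ of an irreducible variety. Choose $U'$ over which $S$ becomes a union of $M$ disjoint sections. By \ref{acvf}, there is a model $\cX$ such that $E$ comes from a constructible relation on $\cX_k\times\{1,\ldots,M\}\times\bbA^n$. We make $\cX$ equivariant by taking the join of its translates. The quotient $Z$ is a constructible set with a constructible action of $G$. After embedding it by $z\mapsto(h(z),(gz)_{g\in G})$ and stratifying, the action and $h$ become morphisms.

Subdividing $U$ does not change the sum, by the exact sequence for $j_!$. Neither does pulling back $Z$ along a map $\nu:\cX''\to\cX$, where $\cX''$ is an equivariant model of a larger torsor with group $G''$. Indeed, $\Psi_\cX$ is the part of $R\nu_*\Psi_{\cX''}$ fixed by the kernel of $G''\to G$, and proper base change applies.

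Hence two presentations may be assumed to share $U'$, $G$ and $\cX$. The bijection between them pulls back to an equivariant definable bijection over $U'(K)$. After enlarging $\cX$, this comes from a $G$-stable constructible subset of $Z_1\times_{\cX_k}Z_2$ projecting bijectively to both factors. On suitable strata the projections are universal homeomorphisms, so the integers agree. Additivity is clear.
\end{proof}

\subsection{Comparison with the usual Euler characteristic}\label{compare}

For $j=0$ we recover the Euler characteristic of a constructible set over $k$. A constructible set $W\subseteq\bbA^j_K$ gives a mixed set $W(K)$, and $\chi(W(K))=\chi(W)$ by proper base change.

An open disc $\beta$ is a formal fibre of a smooth model of $\bbP^1$. For a complex $\cG$ on $\bbA^1_K$, let $\chi(\beta,\cG)$ be the Euler characteristic of the corresponding stalk of $R\Psi\cG$. If $x_1:W\to\bbA^1$ is the first coordinate, proper base change gives
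$$
\chi\bigl(W(K)\cap x_1^{-1}\beta\bigr)=\chi(\beta,Rx_{1!}\Ql).
$$

\begin{lemma}\label{swan}
Let $\cG$ be a constructible complex on $\bbA^1_k$ with quasi-unipotent local monodromy. Let $a\in\bbP^1(k)$, with local coordinate $x_a=x-a$ or $x_\infty=1/x$. For $0\neq\tau\in\m$ and $r\geq0$, put $\beta_r=\{v(x_a-\tau)>(1+r)v(\tau)\}$. Then
$$
\Sw_a\cG=\int_0^\infty\bigl(\rk\cG-\chi(\beta_r,\cG)\bigr)\,dr.
$$
\end{lemma}

\begin{proof}
The question is local at $a$ and additive, so we may assume that $\cG$ is given by a representation $V$ of the group $G$ of a finite Galois extension $k((u))/k((x_a))$. The preimage of $\beta_r$ in the $u$-disc is a union of open discs around the points $gu_0$, where $u_0$ lies over $\tau$.

Let $i(g)$ be the order of $gu-u$ in $u$. Suppose that $u_0$ is a point over $\tau$ nearest to $u$, with $v(u-u_0)=(1+s)v(u_0)$. Then
$$
v(x_a(u)-\tau)=\sum_gv(u-gu_0)=\frac{v(\tau)}{|G|}\sum_g\min(1+s,i(g))=(1+\varphi(s))\,v(\tau),
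$$
where $\varphi$ is the Herbrand function \cite[IV.3]{Se}. Thus the disc around $u_0$ has stabiliser $G^{r+}$, and $\chi(\beta_r,\cG)=\dim V^{G^{r+}}$. The integral of the codimension of this space is the Swan conductor.
\end{proof}

\section{Integrating out one variable}

\subsection{Sheets and good discs}\label{sheets}

Let $\Omega=\dom(E)/E$ be a mixed set over the line $K$, with coordinate $x$. Put $S^{(2)}=S\times_KS$, and fix a definable map
$$
\psi:S^{(2)}\to k^m
$$
such that the relation $\{(w,w'):(s,w)\,E\,(s',w')\}$ depends only on $\psi(s,s')$.

A \emph{sheet} over an open disc $\beta$ is the image of an analytic map $\alpha:D\to S^{(2)}$ from an open disc, such that $x\circ\alpha:D\to\beta$ is finite and $\psi\circ\alpha$ is constant. We call $\beta$ \emph{good} if $S^{(2)}|_\beta$ is a union of sheets. An open subdisc of a good disc is good, because its preimage in $D$ is a union of open discs.

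Let $\tilde S$ be the disjoint union of the smooth projective models of the one-dimensional components of $S^{(2)}$. If $\beta$ is good, each map $\alpha$ lifts to a finite map onto a connected component of $\tilde S|_\beta$. Every component arises in this way, as one sees by taking a sheet through a general point. Hence the sheets correspond bijectively to these components.

\subsection{Leaves}\label{leaves}

Let $C\to\bbP^1$ be a Galois cover with group $H$ over which the generic fibre of $S$ splits into points $s_1,\ldots,s_M$. Let $\beta$ be good, and let $\Lambda'$ be a component of its preimage in $C$, with stabiliser $H'$. Each pair $(s_i,s_{i'})$ maps $\Lambda'$ onto a sheet. Thus the relation
$$
(i,w)\sim(i',w')\quad\text{if}\quad(s_i(y),w)\,E\,(s_{i'}(y),w')
$$
does not depend on $y\in\Lambda'$. Writing $Z_\beta$ for its set of classes, we have
$$
\Omega|_\beta=(\Lambda'\times Z_\beta)/H'.
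$$
The images $\Lambda=\Lambda'/H'_z$ of the sets $\Lambda'\times\{z\}$ are the \emph{leaves} over $\beta$. They partition $\Omega|_\beta$. Equivalently, a leaf is the image in $\Omega$ of $D\times\{w\}$, where $D$ is the projection of a sheet to $S$. We record two properties.
\begin{enumerate}
\item A leaf has exactly one direction over the boundary of $\beta$. At each of its points of type 2, the residue curve is rational and exactly one direction lies over the upward direction.
\item For every $x\in\beta$ we have $\Omega_x\simeq Z_\beta$. The set of leaves over any disc sufficiently close to $x$ is also $Z_\beta$.
\end{enumerate}
For (1), if $z$ is the class of $(i,w)$, then $H'_z$ contains the stabiliser of $s_i$. So there are finite surjections $D\to\Lambda\to\beta$ with $D$ an open disc. The claims hold for $D\to\beta$, and they descend to $\Lambda$. For (2), the stabiliser of a point $y\in\Lambda'$ acts trivially on $Z_\beta$, since it only permutes sections which agree at $y$.

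\subsection{Plain balls}\label{plain}

Let $B$ be a closed ball with a distinguished residue class, and suppose that all its other residue classes are good. Choose a coordinate $\xi$ on the residue line of $B$ which vanishes at the distinguished class. The directions of $\tilde S$ over the other classes are the points of a smooth curve
$$
\tilde S_B\xrightarrow{\ \xi\ }\bbG_m,
$$
finite over $\bbG_m$. They correspond bijectively to sheets, so $\psi$ is a function on $\tilde S_B$. We call $B$ \emph{plain} if every component of $\tilde S_B$ is a cover of the form $\xi=\zeta^e$, and $\psi$ is constant on it.

\begin{lemma}\label{almost-plain}
Let $c\in K$. Among the balls $B(c,r)$ whose residue classes not containing $c$ are good, all but finitely many are plain.
\end{lemma}

\begin{proof}
Take a semistable model of $\tilde S$ on which the zeros and poles of $x-c$ are marked, and through which $\psi$ factors away from the marks. For all but finitely many $r$, the preimage of the circle $v(x-c)=r$ lies in the formal fibres of nodes and marks. On each of these, $\psi$ is constant and $x-c$ is a monomial times a function congruent to $1$.
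\end{proof}

We now let $\Omega$, $S$ and $\psi$ depend definably on a point $b\in K^{j-1}$.

\begin{theorem}\label{fubini}
Let $\Omega$ be a mixed set over $K^{j-1}\times K$. Let $P_b\subseteq K$ be a nonempty finite set, and let $\cV_b$ be a finite set of closed balls meeting $P_b$, both definable in $b$. Assume that, for every $b$,
\begin{enumerate}
\item[(a)] every open disc missing $P_b$ is good;
\item[(b)] every closed ball which meets $P_b$ and is not in $\cV_b$ meets $P_b$ in a single residue class, and is plain.
\end{enumerate}
Let $\Omega^\flat_b$ be the disjoint union of $\Omega|_{\{b\}\times P_b}$ and the set of leaves over those residue classes of balls in $\cV_b$ which miss $P_b$. Then $\Omega^\flat$ is a mixed set over $K^{j-1}$, and
$$
\chi(\Omega^\flat|_X)=\chi(\Omega|_{X\times K})
$$
for every definable $X\subseteq K^{j-1}$. If $\dim\Omega\leq d$, then $\dim\Omega^\flat\leq d$.

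Moreover, if $j=1$ and $\beta$ is a good disc, then $\chi(\Omega|_\beta)$ is the Euler characteristic of the set of leaves over $\beta$.
\end{theorem}

\begin{proof}
\emph{Step 1: a fine model.} By noetherian induction, we may work over a dense open subset $U$ of an irreducible subvariety of $\bbA^{j-1}$. Choose a Galois cover $U'\to U$, and a smooth proper curve $C\to U'$ with connected fibres which is a Galois cover of $\bbP^1_U$ with group $G$. Let $H$ be the subgroup acting trivially on $U'$.

We mark a $G$-stable set of disjoint sections. It includes the preimages of $\infty$, of the branch points, of $P_b$, and of two points in distinct residue classes of each ball in $\cV_b$. We choose the data so that, away from the marks, $S$ pulls back to disjoint sections $s_1,\ldots,s_M$.

By \ref{acvf}, flattening and \ref{curves}, after enlarging $U'$ there is an equivariant semistable marked model $\cC\to\cB$ through which all the maps $\psi(s_i,s_{i'})$ factor. We may enlarge $\cB$ so that $X$, and any other definable datum on the base used below, factors through $\cB_k$. All our equalities then hold after restriction to $X$, and we suppress $X$.

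No element of $H$ exchanges the branches at a node. Otherwise, since $H$ acts freely on the formal fibres of nodes, an annulus would be an \'etale double cover of an open disc, which is impossible for odd $p$.

For each $b$, the quotient by $H$ of the corresponding model over $\cO$ is a semistable marked model of $\bbP^1$. Its components correspond to closed balls, which we call \emph{vertices}. They include the balls of $\cV_b$. Its formal fibres cut $K$ into \emph{tiles}, namely marked points, open discs and annuli, where punctured discs count as annuli. The two ends of an annular tile are distinguished as outer and inner, so the nodes of $\cC_k$ have $G$-invariantly ordered branches.

The relation $\sim$ of \ref{leaves} is constant on each component of the preimage of a tile. Hence, exactly as in \ref{leaves}, the part of $\Omega$ over a disc or annular tile is partitioned into leaves. An annular leaf has one outer and one inner end. The leaves are the $H$-orbits of pairs consisting of a point of the special fibre and a class of $\sim$, so they form mixed sets over $K^{j-1}$.

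\emph{Step 2: annuli contribute nothing.} Consider a definable union of tiles. Let $\sL_{\rm pt}$ be the part of $\Omega$ over its marked points, and let $\sL_{\rm disc}$ be the set of leaves over its disc tiles. We claim that the part of $\Omega$ over this union has Euler characteristic
\begin{equation}\label{e:tiles}
\chi(\sL_{\rm pt})+\chi(\sL_{\rm disc}),
\end{equation}
where both terms are computed over $K^{j-1}$.

The marks are copies of $\cB$. So a presentation of $\sL_{\rm pt}$ over $K^j$ which uses them is also a presentation over $K^{j-1}$, with the same attached integer.

Away from the marks, $\Omega$ is presented by the variety $Z\to\cC_k$ of classes of $\sim$. By \ref{nodes}, the parts of $Z$ over marked points and over nodes contribute zero. The part $Z^\circ$ over smooth unmarked points carries the pullback of $\Psi_\cB$. Since $Z^\circ/H\to\cB_k$, with the action of $G/H$, presents $\sL_{\rm disc}$, we obtain \eqref{e:tiles}.

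\emph{Step 3: rational vertices.} Fix a definable set of vertices. For a normalised component $Y$ of the special fibre over one of them, let $\sim_Y$ be the value of $\sim$ at a general point of $Y$, and assume that this value is constant. Put
$$
\Vtx=\{(Y,z)\}/H,\qquad \Dir=\{(Y,y,z):y\in Y\}/H,
$$
where $z$ runs over the classes of $\sim_Y$. The fibres of $\Dir\to\Vtx$ are the curves $Y/H_{Y,z}$. We claim that, if they are all rational, then
\begin{equation}\label{e:dir}
\chi(\Dir)=2\chi(\Vtx).
\end{equation}

After stratifying $\cB_k$, the curves $Y$ form a smooth proper family $\mathscr Y\to I$ with connected fibres, where $I$ is finite over the stratum. The classes $z$ form a $G$-variety $Z\to I$. Then $\Dir\to\Vtx$ is presented by the proper morphism
$$
(\mathscr Y\times_IZ)/H\to Z/H,
$$
whose fibres are homeomorphic to $\bbP^1$. Its direct images are $\Ql$ in degree $0$ and $\Ql(-1)$ in degree $2$, equivariantly. This gives \eqref{e:dir}.

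\emph{Step 4: contracting good discs.} Let $\cD_b$ be a definable family of disjoint good discs, each of which is a residue class of a vertex. Let $\sL$ be the set of leaves over these discs, in the sense of \ref{leaves}. Define $\sL_{\rm pt}$, $\sL_{\rm disc}$ and the set $\sL_{\rm ann}$ of annular leaves using the tiles contained in these discs.

We apply Step 3 to the vertices contained in these discs. Here $\Vtx$ is the set of points of the leaves in $\sL$ which lie over vertices, and $\Dir$ is the set of directions at them. By \ref{leaves}(1), formula \eqref{e:dir} applies, and the upward directions form a copy of $\Vtx$. So the set $\Dir'$ of the other directions has $\chi(\Dir')=\chi(\Vtx)$.

The outer end of a leaf over a tile is either an element of $\Dir'$ or the unique boundary direction of a leaf in $\sL$. The inner end of an annular leaf is either the unique upward direction at a point of $\Vtx$, or a point over a mark. We obtain definable bijections
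$$
\sL_{\rm disc}\sqcup\sL_{\rm ann}\simeq\Dir'\sqcup\sL,\qquad
\sL_{\rm ann}\simeq\Vtx\sqcup\sL_{\rm pt}.
$$
Hence $\sL$ is a mixed set, and $\chi(\sL)=\chi(\sL_{\rm disc})+\chi(\sL_{\rm pt})$. By Step 2, this is the Euler characteristic of the part of $\Omega$ over $\bigcup\cD_b$.

The last assertion of the theorem follows by taking $\cD=\{\beta\}$, with marks chosen so that $\beta$ is a residue class of a vertex.

\emph{Step 5: plain vertices contribute nothing.} Let $\cD_b$ consist of the residue classes missing $P_b$ of all vertices which meet $P_b$. The complement of their union consists of $P_b$ and annular tiles. By Steps 2 and 4,
$$
\chi(\Omega)=\chi(\Omega^\flat)+\chi(\sL'),
$$
where $\sL'$ is the set of leaves attached to the vertices $B$ which meet $P_b$ and are not in $\cV_b$.

Such a $B$ is plain. Since a leaf has one boundary direction, $\sL'$ is the set of $H$-orbits of triples $(Y,y,z)$, where $y\in Y$ lies over $\bbG_m$ and $z$ is a class of the relation $\sim$ in the direction $y$. By plainness, this relation is independent of $y$. The curve $Y/H_{Y,z}$ is dominated by the completion of a component of $\tilde S_B$. So it is rational, with one point over $\xi=0$ and one over $\xi=\infty$. Thus $\sL'$ is the complement in $\Dir$ of two copies of $\Vtx$, and $\chi(\sL')=0$ by \eqref{e:dir}.

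\emph{Step 6: dimension.} The set of leaves over a good disc $\beta$ is a quotient of $\Omega_{b,x}$ for every $x\in\beta$. Hence, if $\dim\Omega^\flat_b\geq e$, then either $\dim\Omega_{b,x}\geq e$ for some $x$, or $e\geq1$ and $\dim\Omega_{b,x}\geq e-1$ for infinitely many $x$. Each condition confines $b$ to a set of dimension at most $d-e$.
\end{proof}

\part{Difference algebraic geometry}

\section{Frobenius fields}

\subsection{Uniform definability}

We now let $p$, $k$ and a power $q$ of $p$ vary. We write $k_q$ and $K_q$ for the fields of \ref{conv} equipped with $\sigma(x)=x^q$. The language of $K_q$ includes the valuation and the constant $t$. A set is \emph{$\sigma$-definable} if it is given by one formula in all these structures. For a fixed $q$, it is then definable in the sense of \ref{acvf}. Statements about $\sigma$-definable sets are understood to hold for all $p$ beyond a bound which depends only on the formulas.

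A \emph{limit field} $\bbK$ is a nonprincipal ultraproduct of a sequence of fields $K_q$ with $p\to\infty$. It is $\aleph_1$-saturated, and it has residue characteristic zero. A sentence holds for all large $p$ if and only if it holds in all limit fields. A definable set in $\bbK$ is \emph{pseudofinite} if it is finite in almost all factors.

We write $F\langle a\rangle=F(a,\sigma a,\ldots)$. An element is \emph{transformally algebraic} over $F$ if it is a root of a nonzero difference polynomial over $F$, and \emph{transformally transcendental} otherwise.

\subsection{The limit theories}\label{theories}

We use the following results.
\begin{enumerate}
\item The residue field of $\bbK$ is a model of the theory ACFA \cite{Hr}. By \cite{CH}, this theory eliminates imaginaries, and every definable set is the image of a quantifier-free one under a projection with bounded finite fibres. The type of a tuple is determined by the algebraic closure of the inversive difference field it generates. Over any difference subfield there is a unique transformally transcendental $1$-type.
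\item Given a $\sigma$-definable family of finite sets $X_c$ in $k_q$, the parameter space splits into finitely many $\sigma$-definable pieces on which $X_c$ is empty or $\#X_c=\mu q^\delta(1+O(q^{-1/2}))$, for a fixed positive rational $\mu$ and a fixed integer $\delta$ \cite{RT}.
\item By Dor and Hrushovski \cite{DH}, $\bbK$ is a model of a model complete theory $\widetilde{\rm VFA}$. Its models are the perfect inversive valued difference fields in which $\sigma\gamma>n\gamma$ for all values $\gamma>0$ and all $n$, simple residual roots of difference polynomials lift, the residue field is a model of ACFA, the value group is a nonzero $\Q(\sigma)$-vector space, and nonzero additive difference polynomials are surjective. The theory is complete over any algebraically closed inversive subfield. The residue field and the value group are stably embedded and orthogonal. They carry only their structure of a difference field and of an ordered $\Q(\sigma)$-vector space, respectively.
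\end{enumerate}
In particular, a $\sigma$-definable family $X_y\subseteq k^n$ in $K_q$ has a \emph{code}. This is a $\sigma$-definable map $e$ to some $k^m$ such that $X_y=X'_{e(y)}$ for a family $X'$ which is $\sigma$-definable in $k_q$, and such that $e(y)$ depends only on the set $X_y$.

\subsection{Transformal algebraic closures}\label{TN}

For a finite tuple $y$ in $\bbK$, let $K_y$ be the field of elements of $\bbK$ which are transformally algebraic over $\Q\langle t,y\rangle$, and let $k_y$ be its residue field.

Enumerate the difference polynomials $G(X,t,y)$ over $\Z$. Let $T_N(y)$ be the set of roots of those among the first $N$ which remain nonzero in $X$ at $y$. Then $K_y=\bigcup_NT_N(y)$, and $T_N(y)$ is finite in $K_q$.

We shall use the following form of compactness. Suppose that, in every limit field, a first-order condition with parameters $(y,z)$ always has a solution with coordinates in $K_y$. Then, for some $N$, it always has a solution in $K_q$ with coordinates in $T_N(y)$. Indeed, an ultraproduct of counterexamples would contradict the hypothesis.

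\begin{lemma}\label{closure}
\begin{enumerate}
\item The field $K_y$ is an elementary substructure of $\bbK$, and every residue which is transformally algebraic over $k_y$ lies in $k_y$.
\item A pseudofinite $K_y$-definable subset of the residue field or of the value group lies in $k_y$ or in $v(K_y^\times)$, respectively.
\item Every member of a pseudofinite $K_y$-definable family of disjoint balls is defined over $K_y$, and hence meets $K_y$.
\item A $\sigma$-definable family of nonempty subsets of $k^n$ contains a $\sigma$-definable family of nonempty finite subsets.
\end{enumerate}
\end{lemma}

\begin{proof}
A subfield of a model of ACFA which is closed under transformally algebraic elements is again a model. Indeed, in the axioms of ACFA one may cut the correspondence down until it is generically finite, and its solutions in a suitable open set are then transformally algebraic. Applying this to the closure of a code, we obtain (4) by compactness.

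If an integral difference polynomial has nonzero reduction, then every root of the reduction lifts to a root, since this is true in $K_q$. So $k_y$ is closed as claimed, and it is a model of ACFA. The other axioms in \ref{theories}(3) ask for roots of difference polynomials, so they pass to $K_y$. Model completeness gives (1).

A definable set of residues containing a transformally transcendental element contains them all. By saturation, its complement then consists of roots of a nonzero difference polynomial, so the set is not pseudofinite. A pseudofinite subset of the value group is finite by o-minimality. This gives (2).

For (3), the distances between members take finitely many values, and we use induction on their number. If there are several members, the smallest closed ball containing them is defined over $K_y$. By (2), so is each of its residue classes which contains a member. Inside such a class there are fewer distances.
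\end{proof}

The subfield $k\subseteq K$ is not definable, but we can restrict to it.

\begin{lemma}\label{constants}
\begin{enumerate}
\item If $X\subseteq K^m\times k^n$ is $\sigma$-definable, then $X\cap(k^m\times k^n)$ is $\sigma$-definable in $k_q$.
\item Let $e(c,r)\in k^n$ be a $\sigma$-definable function of $c\in K^m$ and of a value $r$. There are finitely many $\rho_i\in\Q(\sigma)$ such that, for $c\in k^m$, the function $e(c,-)$ is locally constant away from the values $\rho_i(q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Work in $\bbK$, and let $F$ be the algebraic closure of the inversive field generated by a tuple from the ultraproduct of the subfields $k$. Choose compatible roots $t^{1/h}$. The valued difference field $F(\sigma^it^{1/h}:i\in\Z,h\geq1)$ depends only on $F$. It has divisible value group and residue field $F$, so its algebraic closure is its henselisation, to which $\sigma$ extends uniquely. By \ref{theories}, the type of the tuple over $t$ is determined by its type in ACFA, and (1) follows by compactness.

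By orthogonality, $e(c,-)$ has finitely many points of discontinuity, and they lie in $v(K_c^\times)$. This group is $\Q(\sigma)v(t)$, because at a nonzero root of a difference polynomial two of its monomials have the same value. Compactness gives (2).
\end{proof}

\section{Counting functions}

\begin{definition}
Let $Y$ be a $\sigma$-definable set. A \emph{basic function} on $Y$ is a rational linear combination of functions $q^{-e}\#X_y$, where $X_y\subseteq k^n$ is a $\sigma$-definable family of finite sets. A family of functions $f:Y\to\Q$, given for all large $p$, is a \emph{counting function} if, for every $N$, there is a basic function $g$ such that $|f-g|\leq q^{-N}$ for all large $p$.
\end{definition}

Counting functions are bounded by powers of $q$, and they form a ring. They are stable under $\sigma$-definable substitutions, definitions by cases, and sums over $\sigma$-definable finite subsets of $k^n$. Every basic function factors through a code. By \ref{constants}, the restriction of a counting function from $K^m$ to $k^m$ is a counting function of $k_q$.

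\begin{proposition}\label{counting}
\begin{enumerate}
\item Rational functions of $q$ are counting functions. So is $1/\#X_y$, for a $\sigma$-definable family of nonempty finite sets $X_y\subseteq k^n$.
\item If $h:Y'\to Y$ is a $\sigma$-definable surjection and $f\circ h$ is a counting function, then so is $f$.
\item Counting functions are stable under sums over $\sigma$-definable finite subsets of $K^m\times k^n$, and over $\sigma$-definable quotients of such sets.
\end{enumerate}
\end{proposition}

\begin{proof}
Item (1) follows by expanding a geometric series, using \ref{theories}(2).

For (2), approximate $f\circ h$ within $q^{-N}$ by $g\circ e$, where $e$ is a code and $g$ is basic. By \ref{closure}(4), choose a nonempty finite $\sigma$-definable subset of $e(h^{-1}y)$. The average of $g$ over it is a counting function of $y$, and it is within $q^{-N}$ of $f(y)$.

For (3), first let $X_y\subseteq K$. By o-minimality, the number of values $v(x-x')$, for distinct $x,x'\in X_y$, is bounded, and we use induction on it. The case of at most one point is clear. Otherwise, adjoin to the parameters two points $x_0,x_1\in X_y$ with $v(x_1-x_0)$ minimal. Taking the residue of $(x-x_0)/(x_1-x_0)$ maps $X_y$ onto a finite subset of $k$, and the fibres have fewer distances. So the sum is a counting function of $(y,x_0,x_1)$, and hence of $y$ by (2).

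Now distribute a unit mass over $X_y$ by dividing it equally among the residue classes at each stage of this induction. By (1) and (2), the mass of a point is a counting function. Treating one coordinate at a time, we obtain sums over any finite $X_y\subseteq K^m\times k^n$, together with a counting function of total mass one on $X_y$. To sum over a quotient, we weight each equivalence class by such a function.
\end{proof}

\begin{lemma}\label{point}
Suppose that $\chi(W_c)$ is a counting function for every $\sigma$-definable family of sets $W_c\subseteq k^n$ of dimension at most $d$. Let $S_y\subseteq K^N$ be a $\sigma$-definable family of finite sets, and let $E_y$ be a $\sigma$-definable partial equivalence relation on $S_y\times k^n$ whose quotient $R_y$ has dimension at most $d$. Then $\chi(R_y)$ is a counting function.
\end{lemma}

\begin{proof}
For $\rho\in R_y$, let $T(\rho)$ be the set of $s\in S_y$ such that $\rho$ has a representative $(s,w)$. Then $R_y$ is the disjoint union of the finitely many sets $R_{y,T}=\{\rho:T(\rho)=T\}$.

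For $s\in T$, the set $R_{y,T}$ is a quotient of a subset of $\{s\}\times k^n$. By elimination of imaginaries, it is in definable bijection with a member of a $\sigma$-definable family in $k_q$. So $\chi(R_{y,T(s,w)})$ is a counting function of $(y,s,w)$.

For fixed $s$, the relation $T(s,w)=T(s,w')$ has finitely many classes, and their codes form a finite subset of some $k^m$. Hence the sets $T$ which occur are indexed by a $\sigma$-definable quotient of a finite subset of $K^N\times k^m$. We conclude by \ref{counting}.
\end{proof}

\section{Difference curves over valued fields}

\subsection{Charts}\label{chartdef}

A \emph{chart} $\fc=(F,\alpha)$ consists of polynomials $F_2,\ldots,F_n\in\cO[W,W']$ in two $n$-tuples of variables, and an affine linear map $\alpha$ defined on $K^n$. Its \emph{complexity} is the maximum of $n$ and the degrees of the $F_i$. Let
$$
W_\fc=\bigl\{\bar w\in k^n:\bar F(\bar w,\sigma\bar w)=0,\ \det(\partial\bar F_i/\partial W_j)_{i,j\geq2}(\bar w,\sigma\bar w)\neq0\bigr\}.
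$$
For $\bar w\in W_\fc$, let $D(\fc,\bar w)$ be the set of solutions $w\in\cO^n$ of $F(w,\sigma w)=0$ with residue $\bar w$.

In $K_q$ the derivative of $\sigma$ vanishes. So $W_\fc$ is the special fibre of a smooth $\cO$-curve, and $D(\fc,\bar w)$ is one of its formal fibres. It is an open disc with coordinate $w_1$.

Every open subdisc is of the same form, with no greater complexity. Indeed, such a subdisc is $D(\fc,\bar w)\cap(w_0+\lambda\m^n)$ with $\lambda\in\cO$ and $w_0\in D(\fc,\bar w)$. It is described by the equations
$$
\lambda^{-1}F(w_0+\lambda W,\ \sigma w_0+\sigma(\lambda)W')=0,
$$
which are integral because $\lambda$ divides $\sigma\lambda$.

\begin{theorem}\label{charts}
Let $\bbK$ be a limit field, and let $K_0=K_y$, with residue field $k_0$. Let $x\in\bbK$ be integral with $\bar x\notin k_0$, and let $a$ be a finite tuple which contains $x$ and is transformally algebraic over $K_0\langle x\rangle$. Then there are a chart $\fc$ over $K_0$ and a point $w\in D(\fc,\bar w)$ such that $a=\alpha(w)$, where the component of $\alpha$ giving $x$ is a coordinate function.
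\end{theorem}

\begin{proof}
Let $L$ be the algebraic closure of $K_0\langle a\rangle$, and let $l$ be its residue field. By \ref{closure}, $\bar x$ is transformally transcendental over $k_0$. The degree $\trd(L/K_0\langle x\rangle)$ is finite, and hence so is $\trd(l/k_0\langle\bar x\rangle)$. Comparing these extensions with their images under $\sigma^N$, we find
\begin{equation}\label{e:trd}
\trd(L/\sigma^NL)=\trd(l/\sigma^Nl)=N.
\end{equation}

\emph{Step 1. Every $f\in L\setminus K_0$ has the form $c+\lambda g$, with $c,\lambda\in K_0$, $g$ integral and $\bar g\notin k_0$.}

The element $f$ is transformally transcendental over $K_0$, so $x$ is transformally algebraic over $K_0\langle f\rangle$. Reducing an equation for $x$, we see that the residue field of $K_0\langle f\rangle$ is larger than $k_0$.

Suppose that $v(f-c)$ has no maximum for $c\in K_0$, and let $G$ be a nonzero difference polynomial over $K_0$. Its roots lie in $K_0$ and form a pseudofinite set. So some $c\in K_0$ is strictly closer to $f$ than all of them. Factorising $G$ in the fields $K_q$ shows that $G(f)/G(c)$ has residue $1$. Thus $K_0\langle f\rangle$ would have residue field $k_0$.

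Hence the maximum is attained at some $c$. If $v(f-c)$ were outside the $\Q(\sigma)$-space $v(K_0^\times)$, the difference monomials in $f-c$ would have distinct values modulo that space, and the residue field would again be $k_0$. So $v(f-c)=v(\lambda)$ with $\lambda\in K_0$, and $\bar g\notin k_0$ by maximality. In particular, $v(L^\times)=v(K_0^\times)$.

\emph{Step 2. A finite tuple of $l$ is algebraically independent from $\sigma^Nl$ over $k_0$, for large $N$.}

The loci of the tuple over the fields $\sigma^Nl$ are irreducible and increase with $N$, so they stabilise. The limit is defined over $\bigcap_N\sigma^Nl$, and we claim that this field is $k_0$. An element $\bar f\in l\setminus k_0$ is transformally transcendental, so $\bar x$ is transformally algebraic over $k_0\langle\bar f\rangle$ and $\trd(l/k_0\langle\bar f\rangle)$ is finite. Thus $l$ cannot contain all the elements $\sigma^{-N}\bar f$.

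\emph{Step 3. Every finite-dimensional $K_0$-subspace of $L$ has an orthonormal basis,} that is, an integral basis whose residues are linearly independent over $k_0$.

Let $h_1,\ldots,h_s$ be orthonormal, and let $h$ lie outside their span. It suffices to show that $v(h-\sum c_ih_i)$ attains a maximum for $c_i\in K_0$.

By Step 2, choose $N$ so that the $\bar h_i$ are linearly independent over $\sigma^Nl$. Lift a transcendence basis of $l$ over $\sigma^Nl$ to $u_1,\ldots,u_N\in L$. By \eqref{e:trd}, $L$ is algebraic over $(\sigma^NL)(u)$, which carries the Gauss valuation. The residue characteristic is zero and the value group is divisible, so the valuation ring of $L$ is the strict henselisation of the Gauss ring. Consequently the derivations $\partial/\partial u_i$ do not decrease values on $L$. The induced derivations of $l$ have field of constants $\sigma^Nl$.

By the generalised Wronskian criterion \cite[II.1]{Ko}, there are monomials $\theta_1,\ldots,\theta_s$ in these derivations such that $\det(\theta_jh_i)$ is a unit. Define $\gamma_i\in L$ by $\theta_jh=\sum_i\gamma_i\theta_jh_i$. For any $c_i\in K_0$ we have
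$$
\theta_j\Bigl(h-\sum_ic_ih_i\Bigr)=\sum_i(\gamma_i-c_i)\theta_jh_i,
\quad\text{whence}\quad
v(\gamma_i-c_i)\geq v\Bigl(h-\sum_ic_ih_i\Bigr).
$$
By Step 1, $\gamma_i$ has a best approximation $c_i^*\in K_0$, and then $v(c_i^*-c_i)\geq v(\gamma_i-c_i)$. Therefore the maximum is attained at $(c_i^*)$.

\emph{Step 4. If $A\subseteq L$ is algebraically closed and of finite transcendence degree over $K_0$, then its residue field $\bar A$ satisfies $\trd(\bar A/k_0)=\trd(A/K_0)$.}

Lift a transcendence basis of $\bar A$ over $k_0$ to a tuple $z$ in $A$. By Step 2, for large $N$ we can extend $\bar z$ to a transcendence basis $(\bar z,\bar z')$ of $l$ over $\sigma^Nl$. Let $L'$ be the algebraic closure of $(\sigma^NL)(z')$. Its residue field is linearly disjoint from $\bar A$ over $k_0$. So orthonormal families in $L'$ remain linearly independent over $A$, and Step 3 shows that $L'$ and $A$ are linearly disjoint over $K_0$. By \eqref{e:trd},
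$$
\trd(A/K_0)\leq\trd(L/L')=\trd(\bar A/k_0).
$$
The opposite inequality always holds.

\emph{Step 5: the chart.} Let $A_n$ be the algebraic closure of $K_0(a,\ldots,\sigma^na)$. The numbers $\trd(A_{n+1}/A_n)$ are non-increasing, and they eventually equal $1$. Fix such an $A=A_n$. Then $A\cdot\sigma A$ has transcendence degree one over $\sigma A$. Choose $z$ as in Step 4, with $x$ among its coordinates, so that $A$ is algebraic over $K_0(z)$.

Some coordinate $u$ of $z$ has residue transcendental over $k_0(\sigma\bar z)$. Otherwise $\bar A=\sigma\bar A$, and $\bar A$ would contain all the $\sigma^i\bar x$. It follows that $K_0(u,\sigma z)$ carries the Gauss valuation, and that $A$ is algebraic over it.

Let $b_1,\ldots,b_r$ list the coordinates of $z$, together with those of $a$ scaled by nonzero elements of $K_0$ so as to be integral. As in Step 3, they lie in the strict henselisation of the Gauss ring. Hence there are an integral element $\eta$ and polynomials $f$, $P_i$, $Q_i$ with integral coefficients in $K_0$ such that
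$$
f(\eta,u,\sigma z)=0,\qquad Q_i(\eta,u,\sigma z)\,b_i=P_i(\eta,u,\sigma z),
$$
where $\partial f/\partial\eta$ and the $Q_i$ take unit values. These are the equations of a chart in $w=(u,\eta,b_1,\ldots,b_r)$, since the Jacobian matrix with respect to $(\eta,b)$ is triangular with unit diagonal.
\end{proof}

\subsection{Uniform mixed sets}

A family $\Omega_y$ of mixed sets over $K^j$ is \emph{uniform} if, in \ref{mixed}, we can take $S=\{(b,s):s\in T_N(y,b)^N\}$ for some $N$, and $E$ is $\sigma$-definable. For example, every $\sigma$-definable family of subsets of $K^j$ is uniform.

\begin{theorem}\label{uniform}
Let $\Omega_y$ be a uniform family of mixed sets over $K^j$, with $j\geq1$. There are $\sigma$-definable families $P$ and $\cV$ which satisfy the hypotheses of \ref{fubini}, and for which $\Omega^\flat_y$ is again uniform.
\end{theorem}

\begin{proof}
We absorb $b\in K^{j-1}$ into $y$, and we let $\psi(s,s')$ be the code of the relation $\{(w,w'):(s,w)\,E\,(s',w')\}$.

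Consider a set $\alpha(D(\fc,\bar w))\subseteq S^{(2)}$ on which $\psi$ is constant, and whose image under $x$ is an open disc $\beta$. In $K_q$ it is a sheet, because a polynomial function which maps a formal fibre onto an open disc is finite. We call it an \emph{$N$-sheet} if $\fc$ has complexity at most $N$, and we call $\beta$ \emph{$N$-good} if $S^{(2)}|_\beta$ is a union of $N$-sheets. These conditions are $\sigma$-definable. By \ref{chartdef}, subdiscs of $N$-good discs are $N$-good.

\emph{Step 1: generic residue classes.} Work in a limit field. Let $y'$ extend $y$, and let $B=B(c,v(\lambda))$ with $c,\lambda\in K_{y'}$. Let $s\in S^{(2)}$ lie over a residue class of $B$ whose coordinate $\xi$ is not in $k_{y'}$. We claim that $s$ lies on a sheet over this class which is given by a chart over $K_{y'}$.

By \ref{charts}, we have $s\in\alpha(D(\fc,\bar w))$ for a chart over $K_{y'}$ in which $(x-c)/\lambda$ is a coordinate $w_i$. Consider such a chart in $K_q$. On a component of $W_\fc$ where $\bar w_i$ is not constant, $x\circ\alpha$ maps each formal fibre onto a residue class of $B$. By \ref{acvf}(1), all but finitely many of these formal fibres either give sheets or are disjoint from $\alpha^{-1}(S^{(2)})$. On the other components, $\bar w_i$ takes finitely many values. Thus the values of $\bar w_i$ at which the claim can fail form a pseudofinite $K_{y'}$-definable set. By \ref{closure}(2), it does not contain $\xi$.

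\emph{Step 2. There is an $N$ such that every closed ball of $K_q$ has only finitely many residue classes which are not $N$-good.}

Otherwise, take an ultraproduct of counterexamples with $N,p\to\infty$, and let $y'$ include parameters for the ball. By saturation, there is a point $s$ which lies on no $N$-sheet over its residue class, for any $N$, and whose coordinate $\xi$ is transformally transcendental over the countable residue field of $\Q\langle t,y'\rangle$. Then $\xi\notin k_{y'}$, contrary to Step 1.

Fix such an $N$, and call an open disc \emph{bad} if it is not $N$-good. An open disc containing a bad disc is bad.

\emph{Step 3: the set $P$.} We first fix $q$, and show that some finite subset of $K$ meets all bad discs. Suppose not. In a saturated elementary extension of the valued field $K$, there is then a bad disc $\beta$ missing $K$. Let $B$ be the closed ball of which $\beta$ is a residue class, and let $r$ be its radius. Infinitely many residue classes of $B$ miss $K$. Their points all have the same distances to the elements of $K$, so they have the same type over $K\cup\{r\}$. Hence these classes are all bad. This contradicts Step 2, which persists in elementary extensions because finite constructible subsets of $k$ have bounded size in families.

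Now consider the balls all of whose enclosing open discs are bad. Each of them meets our finite set. By o-minimality, those which contain a given point have a least member, if there are any. So every bad disc contains a minimal such ball. The minimal ones are disjoint and finite in number, and they form a $\sigma$-definable family.

By \ref{closure}(3) and compactness, they all meet $P=T_{N'}(y)$ for some $N'$, and we may assume that $P$ is nonempty. Every open disc missing $P$ is then $N$-good, which gives hypothesis (a).

\emph{Step 4: the set $\cV$.} Let $B$ be a closed ball which meets $P$ in a single residue class. Choose $c\in P\cap B$ and $\lambda$ with $B=B(c,v(\lambda))$, and let $\xi$ be the residue of $(x-c)/\lambda$. For a chart $\fc$ of complexity at most $N$, let $W_{\fc,B}$ be the set of $\bar w\in W_\fc$ which give a sheet over a residue class of $B$ missing $P$. It carries the functions $\xi$ and $\psi$, and the equivalence relation of giving the same sheet. These data have a code in a fixed $k^m$. Let $X_B\subseteq k^m$ be the set of codes obtained as $\fc$, $c$ and $\lambda$ vary.

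We claim that, for fixed $q$, the set $X_B$ determines whether $B$ is plain. If a component of $W_\fc$ meets $W_{\fc,B}$, then $\alpha$ induces a nonconstant morphism from it to the completion of $\tilde S_B$, and almost all of its points lie in $W_{\fc,B}$. So $W_{\fc,B}$ is open in the smooth curve $W_\fc$, and its quotient by the equivalence relation is identified with an open subset of $\tilde S_B$. These open subsets cover $\tilde S_B$, because the residue classes are $N$-good. Hence $B$ is plain if and only if, on every irreducible component of every $W_{\fc,B}$, the function $\psi$ is constant and the quotient is birational, up to Frobenius, to a cover $\xi=\zeta^e$. This can be read from $X_B$.

Let $\cV$ consist of the closed balls which meet $P$ in several residue classes, together with the balls $B(c,r)$, $c\in P$, at which $r\mapsto X_{B(c,r)}$ is not locally constant. This family is $\sigma$-definable, and it is finite by \ref{acvf}(3). Any other closed ball meeting $P$ lies in an open interval of radii on which $X_{B(c,r)}$ is constant. By \ref{almost-plain}, some ball of that interval is plain, and so they all are. This gives hypothesis (b).

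\emph{Step 5: uniformity of $\Omega^\flat$.} A chart $\fc$, a point $\bar w$ giving a sheet, and a point of $k^n$ together describe a leaf. The conditions that this leaf belong to $\Omega^\flat$, and that two such descriptions give the same leaf, are $\sigma$-definable. By compactness, it remains to show that in a limit field every leaf in $\Omega^\flat$ is described by a chart over $K_y$.

By \ref{closure}, the points of $P$ and the balls of $\cV$ are defined over $K_y$. Since leaves are disjoint, it suffices to find one element of the leaf, represented by a point $s\in S$, and a sheet through $(s,s)$ given by a chart over $K_y$. If the residue class is not defined over $K_y$, this is Step 1. If it is, take $s$ over a $K_y$-point of the class. Then $s$ has coordinates in $K_y$, and $(s,s)$ lies on an $N$-sheet. The chart can be chosen over $K_y$, because $K_y$ is an elementary substructure.

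Finally, the points of $S$ over $P$ have coordinates in $K_y$, so the part $\Omega|_P$ of $\Omega^\flat$ is uniform as well.
\end{proof}

\section{Euler characteristics of difference schemes}\label{s:main}

The following statement contains \ref{thmB}, because a basic function can be written as $(\#A_c-\#B_c)/rq^e$.

\begin{theorem}\label{main}
For every family $W_c\subseteq k^n$ which is $\sigma$-definable in $k_q$, the function $c\mapsto\chi(W_c)$ is a counting function.
\end{theorem}

\begin{proof}
We use induction on a bound $d$ for $\dim W_c$ and, for fixed $d$, on $n$. The cases $d<0$ and $n=0$ are trivial.

Let $\cG=Rx_{1!}\Ql$ for the first coordinate $x_1:W_c\to\bbA^1$, summing over strata if $W_c$ is not locally closed. Let $W_{c,a}$ be the fibre over $a$. The Grothendieck--Ogg--Shafarevich formula \cite[X]{SGA5} reads
\begin{equation}\label{e:gos}
\chi(W_c)=\rk\cG-\sum_{a\in k}\bigl(\rk\cG-\chi(W_{c,a})+\Sw_a\cG\bigr)-\Sw_\infty\cG.
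\end{equation}
By the induction on $n$, the function $\chi(W_{c,a})$ is a counting function of $(c,a)$.

The set $W_c(K)$ is a uniform mixed set over $K^n$. Applying \ref{uniform} and \ref{fubini} $n-1$ times, we obtain a uniform mixed set $\Omega_c$ over $K$, of dimension at most $d$, such that
$$
\chi(\Omega_c|_X)=\chi(W_c(K)\cap x_1^{-1}X)
$$
for every definable $X\subseteq K$. One more application of \ref{uniform} gives a $\sigma$-definable finite set $P_c$ such that every open disc $\beta$ missing $P_c$ is $N$-good. Let $R_{c,\beta}$ be the set of leaves over such a disc. By \ref{compare} and \ref{fubini},
\begin{equation}\label{e:disc}
\chi(\beta,\cG)=\chi(R_{c,\beta}).
\end{equation}
The set $R_{c,\beta}$ is a $\sigma$-definable quotient of $\Omega_{c,x}$, for each of the infinitely many $x\in\beta$. So it has dimension at most $d-1$. By the induction on $d$ and \ref{point}, the quantity \eqref{e:disc} is a counting function of $c$ and of the centre and radius of $\beta$.

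\emph{The support of the sum.} Let $\Sigma_c\subseteq k$ be the set of residues of $P_c\cap\cO$. It is finite, and it is $\sigma$-definable in $k_q$ by \ref{constants}. If $a\notin\Sigma_c$, then the disc $a+\m$ is good. Its points other than $a$ are transcendental over $k$, so \ref{leaves}(2) gives $\rk\cG=\chi(W_{c,a})$. It also gives $\chi(\beta,\cG)=\rk\cG$ for all discs $\beta$ sufficiently close to $a$. By \ref{swan}, with $v(\tau)$ large, we have $\Sw_a\cG=0$.

Hence the sum in \eqref{e:gos} runs over $\Sigma_c$. Moreover, $\rk\cG$ is a counting function by \ref{counting}(2).

\emph{The conductors.} Let $a\in\bbP^1(k)$. For all but finitely many $\xi\in k^\times$, the discs
$$
\beta_r=\{v(x_a-\xi t)>1+r\},\qquad r\geq0,
$$
miss $P_c$. On the set of such $(c,a,\xi)$, the integer $\chi(\beta_r,\cG)$ is within $1/q$ of a basic function, so it is determined by a code $e(c,a,\xi,r)$. By \ref{constants}(2), there are $0=\rho_0<\cdots<\rho_s$ in $\Q(\sigma)$ such that it is constant between consecutive values $\rho_i(q)$, and beyond the last one. Writing $r_i$ for the midpoints, \ref{swan} gives
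$$
\Sw_a\cG=\sum_{i=0}^{s-1}\bigl(\rho_{i+1}(q)-\rho_i(q)\bigr)\bigl(\rk\cG-\chi(\beta_{r_i},\cG)\bigr).
$$
This is a counting function of $(c,a,\xi)$, and hence of $(c,a)$ by \ref{counting}(2).

Every term of \eqref{e:gos} is now a counting function, and the sum runs over a $\sigma$-definable finite set.
\end{proof}

\begin{corollary}\label{valued}
For every $\sigma$-definable family $\Omega_y\subseteq K^n$, the function $y\mapsto\chi(\Omega_y)$ is a counting function.
\end{corollary}

\begin{proof}
Apply \ref{uniform} and \ref{fubini} $n$ times, and then \ref{point} and \ref{main}.
\end{proof}

\subsection{Finite sets}\label{finite}

To pass to \ref{thmA}, we need the finite case in the following form, which we derive from \cite{SV}. Fix $p$, and let $X$ be a set defined by a formula of difference rings with parameters in $\bar\F_p$, finite for all large $q=p^n$. Then, for large $n$, the number $\#X$ is a sum $\sum c_i\alpha_i^n$ with $c_i$ algebraic and $\alpha_i$ Weil $p$-numbers.

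It suffices to prove this for $n$ in a neighbourhood of each element of $\hat\Z$. So we may assume that $\sigma$ acts in a fixed way on any finite field of definition which occurs. By \ref{theories}(1) and inclusion--exclusion on fibre powers, we may assume that
$$
X=\{x\in U:(x,\sigma x)\in Y\},\qquad Y\subseteq U\times U^{(q)}.
$$
By induction on dimension, we may take $U$ smooth, $U$ and $Y$ irreducible, and both projections dominant, and we may shrink $U$. Then $\dim Y=\dim U$, since otherwise $X$ is nonempty by \cite{Hr} and has positive dimension.

In this situation, \cite[Section~2]{SV} shows that, after shrinking $U$ and for large $q$, the number $\#X$ is a rational linear combination of intersection numbers $\gamma_J\cdot\Gamma_{X_J,q}$. Here the $X_J$ are smooth and projective, the $\gamma_J$ are cycles on $X_J\times X_J^{(q)}$, and $\Gamma_{X_J,q}$ is the graph of Frobenius. The construction depends on $q$ only through the action of $\sigma$ on a finite field of definition $\F_{p^m}$.

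For $n=n_0+mh$, each of these numbers is a fixed linear functional of $\Phi^h$, where $\Phi$ is the $p^m$-Frobenius of $X_J$ in the algebra of correspondences over $\F_{p^m}$ modulo numerical equivalence. This algebra is semisimple \cite{Ja} and $\Phi$ is central, so the minimal polynomial of $\Phi$ has simple roots. They are Weil numbers by \cite{De}, and the claim follows.

\subsection{Proof of Theorem~\ref{thmA}}

The systems of the given shape form a $\sigma$-definable family $W_c$, where $c$ is the tuple of coefficients. Let $p_0$ be the bound in \ref{thmB}. Fix $p>p_0$ and $c$ with coordinates in $\bar\F_p$, and put
$$
f(T)=\sum_{n\geq1}\chi(M_{p^n}(X))\,T^n\in\Z[[T]].
$$
By \ref{thmB} and \ref{finite}, we have $f=g+h$, where $h$ is holomorphic for $|T|<p$ and $g$ is a rational function. The finite poles of $g$ are simple, and their reciprocals are Weil $p$-numbers divided by powers of $p$.

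A power series with integer coefficients which is meromorphic on a disc of radius greater than one is rational \cite{Bo}. So $f$ is rational. By Fatou's lemma, the reciprocals of its poles are algebraic integers, and each of them therefore has a conjugate of absolute value at least one. The poles of $f$ are stable under conjugation, with their multiplicities, and those in the closed unit disc are poles of $g$. Hence all the finite poles of $f$ are simple, and their reciprocals are Weil $p$-numbers. Expanding in partial fractions gives the formula. \qed

\section{Comparison to literature}\label{s:lit}

\subsection{Work of Toma\v si\'c}

The relative \'etale cohomology of \cite{To2} is the cohomology of the underlying scheme of $X$, usually of infinite type, together with its difference operator. Our theorems concern the finite-dimensional cohomology of the Frobenius reductions of $X$, and we do not compare the two. When the reductions are finite, $\chi(M_q(X))$ is the number of points, and the zeta function in the introduction is the one attached to these counts in \cite{To1}.

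\subsection{Work of Hrushovski, Shuddhodan and Varshavsky}

The papers \cite{Hr}, \cite{Sh} and \cite{SV} treat finite reductions, and we use them as input. In positive dimension, \cite{Hr} relates the dimension of $M_q(X)$ to the transformal dimension of $X$. Hils, Hrushovski, Ye and Zou \cite{HHYZ} prove equidimensionality away from a special subvariety, and use it to estimate numbers of points in finite difference fields. We know of no earlier result on the dependence on $q$ of the Euler characteristic of a general Frobenius reduction, even for curves.

\subsection{Work of Dor--Hrushovski}

The model theory in \cite{DH} is essential to the second part. That paper also announces, without proof, an exponential sum formula for the size of finite sets definable in $K_q$. The formula is attributed there, in large characteristic, to an unpublished thesis of Dor. The analysis of a finite set through its tree of balls, which we use in \ref{closure} and \ref{counting}, comes from \cite{Hr} and \cite{DH}. Corollary~\ref{valued} is a counterpart for infinite sets.

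Theorem~\ref{charts} is a difference analogue of the stability theorem of Grauert and Remmert, in the form given in \cite{Te}. A uniformisation theorem for transformal discrete valuations appears in \cite{Hr}.

\subsection{Integration in valued fields}

The idea of exchanging valued field variables for residue field variables, one at a time, is taken from motivic integration, in particular from Hrushovski and Kazhdan \cite{HK}, who work in residue characteristic zero. An additive Euler characteristic for semi-algebraic sets was constructed by Martin \cite{Ma}. The finiteness argument for bad discs follows the treatment of curves by Hrushovski and Loeser \cite{HL}. The description of ramification groups by components of preimages of discs, used in \ref{swan}, is the classical case of the theory of Abbes and Saito \cite{AS}. The use of Borel's criterion for a zeta function goes back to Dwork \cite{Dw}.

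\end{document}
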